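\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\renewcommand{\L}{\Lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\bar d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Optimal Gaussian Gabor Frame Bounds at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C15, 33E05}
\keywords{Frame Bounds, Gabor Frames, Hexagonal Lattice, Theta Functions.}

\begin{document}

\begin{abstract}
We study the sharp bounds of Gabor systems generated by the standard Gaussian and a lattice. We prove that the hexagonal lattice is the unique minimizer of the upper bound at every density, and the unique maximizer of the lower bound at every density greater than one. This establishes the conjecture of Strohmer and Beaver without the restriction to even densities.
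\end{abstract}

\maketitle

\section{Introduction and Main Result}

In 2003 Strohmer \& Beaver \cite{StrBea03} conjectured that, among all lattices of a given density $\delta>1$, the hexagonal lattice produces the best conditioned Gaussian Gabor frame. Faulhuber \& Steinerberger \cite{FauSte17} solved the corresponding problem for rectangular lattices of integer density. They also proposed the stronger conjecture that the hexagonal lattice optimizes each of the two frame bounds separately; see also \cite[Conjecture III.2]{Fau19}.

If $\delta$ is an even integer, Janssen's formulas \cite{Jan96} identify the frame bounds with the extreme values of a Gaussian lattice sum. Faulhuber \cite{Fau18} combined this with Montgomery's theorem \cite{Mon88} and showed that the hexagonal lattice minimizes the upper bound for even $\delta$. B\'etermin, Faulhuber \& Steinerberger \cite{BFS21} proved that it also maximizes the minimum of the lattice sum, and they list the conjecture of Strohmer \& Beaver among the consequences. The passage from these lattice sums to frame bounds requires even density, however (see \cite[Section III]{Fau19}). To our knowledge the problem has remained open for every other $\delta>1$. We solve it for all densities.

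\begin{theorem}[Main Result]\label{thm_main}
Let $g_0(x)=2^{1/4}e^{-\pi x^2}$, and let $A(\L)$ and $B(\L)$ be the sharp lower and upper frame bound of the Gabor system $\mathcal G(g_0,\L)$. Let $\L\subset\R^2$ be a lattice of density $\delta$ which is not a rotation of the hexagonal lattice
\[
\L_h=\sqrt{\frac{2}{\sqrt3\,\delta}}\begin{pmatrix}1&1/2\\0&\sqrt3/2\end{pmatrix}\Z^2 .
\]
Then
\[
B(\L_h)<B(\L)\quad\text{for every }\delta>0,\qquad A(\L_h)>A(\L)\quad\text{for every }\delta>1 .
\]
In particular, for every $\delta>1$ the condition number $B/A$ is minimal exactly for the hexagonal lattices.
\end{theorem}

The range of densities is complete, since $A(\L)=0$ for $\delta\le1$ by the work of Lyubarskii \cite{Lyu92} and Seip \cite{Sei92}.

For general $\delta$ the frame operator is a Harper-type operator, and no formula for the edges of its spectrum is available. We therefore compare the edges without computing them. We take a symmetric extremal state of the hexagonal frame operator and conjugate it by a phase function adapted to $\L$. This gives a trial state for $\L$, and rough information on three moments of the unknown state suffices to estimate it. Shearing a lattice at fixed height is Montgomery's idea \cite{Mon88}, brought to frame bounds in \cite{Fau18}. Our moment inequalities are in the spirit of the norm estimates for Harper operators in \cite{BVZ97,BocZah05}. For the lower bound near $\delta=1$ we use a theorem of Luo \& Wei \cite{LuoWei24}. The other tools are Poisson summation and Jacobi's product formulas \cite[Chap.~XXI]{WhiWat}. All decimal constants come from evaluating explicit elementary functions and are rounded in the safe direction.

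Section \ref{sec_frames} brings the frame operator into a convenient form, and Section \ref{sec_moments} estimates the moments. Sections \ref{sec_shear} and \ref{sec_dilation} describe the effect of a shear and of a dilation. Section \ref{sec_near} treats a large neighbourhood of the hexagonal lattice, which contains the square lattice. Section \ref{sec_far} deals with the remaining lattices and completes the proof.

\section{Gabor Frames and States}\label{sec_frames}

Let $\rho(u,v)f(x)=e^{2\pi iv(x-u/2)}f(x-u)$. The bounds $A(\L)$ and $B(\L)$ are the minimum and the maximum of the spectrum of the frame operator
\[
S_\L f=\sum_{\lambda\in\L}\langle f,\rho(\lambda)g_0\rangle\rho(\lambda)g_0=\delta\sum_{\mu\in\delta\L}e^{-\pi|\mu|^2/2}\rho(\mu)f .
\]
The second expression is Janssen's representation. The duality principle gives $B(\L)=\delta B(\delta\L)$; see \cite{Jan95,RonShe97} and \cite[Chap.~7 and 9]{Gro01} for both facts. As $\delta\L$ has density $1/\delta$, we assume from now on that
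\[
\delta=1+\eps\ge1 .
\]

Let $\I=\{(l,k):k\in\Z,\ l\in\Z+k/2\}$. Orthogonal maps do not change the frame bounds, so we may write
\[
\L=(\delta y)^{-1/2}\{(l-k\xi,\,ky):(l,k)\in\I\},\qquad \xi\in\R,\ y>0 .
\]
Any primitive vector of $\L$ can be chosen to correspond to $(1,0)$. Its squared length is then $1/(\delta y)$. The hexagonal lattice has $\xi=0$ and $y=y_h=\sqrt3/2$. We abbreviate
\[
a=\frac{\pi\delta}{\sqrt3},\quad q=e^{-a},\quad b=\frac{\pi\delta y}2,\quad c=\frac{\pi\delta}{2y},\quad p=\frac{\pi^2}{c}=\frac{2\pi y}{\delta},\quad w(u)=e^{-pu^2}.
\]
For a bounded function $F=F(s)$ we put $[F]_kf(x)=F(x+\delta k/2)f(x+\delta k)$. The operators $W_{l,k}=[e^{2\pi ils}]_k=\rho(-\delta k,l)$ satisfy
\begin{equation}\label{eq_comm}
W_{l,k}W_{l',k'}=e^{\pi i\delta(l'k-lk')}W_{l+l',k+k'} .
\end{equation}
A metaplectic operator \cite{Fol89} conjugates $\delta^{-1}S_\L$ to
\[
G=\sum_{(l,k)\in\I}e^{-c(l-k\xi)^2-bk^2}W_{l,k}=\sum_{k\in\Z}[\beta_k]_k,
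\]
where, by Poisson summation,
\begin{equation}\label{eq_beta}
\beta_k(s)=e^{-bk^2}\!\!\sum_{l\in\Z+k/2}\!\!e^{-c(l-k\xi)^2}e^{2\pi ils}
=\sqrt{\frac\pi c}\,e^{-bk^2}\sum_{j\in\Z}(-1)^{jk}w(s-j)e^{2\pi ik\xi(s-j)} .
\end{equation}
We write $\beta_k^0$ for $\beta_k$ with $\xi$ replaced by $0$. For the hexagonal lattice, $G$ becomes
\[
G_h=\sum_{z\in\I}q^{N(z)}W_z,\qquad N(l,k)=l^2+\tfrac34k^2\in\{0,1,3,4,7,9,12,13,\dots\}.
\]

A \emph{state} is a positive linear functional $\omega$ on the bounded operators on $L^2(\R)$ with $\omega(I)=1$. On a self-adjoint operator it takes a value between the edges of the spectrum.

\begin{lemma}\label{lem_state}
There are states with $\omega_+(G_h)=\max\spec G_h$ and $\omega_-(G_h)=\min\spec G_h$ such that the following holds for $\omega=\omega_\pm$.
\begin{enumerate}
\item[(a)] The moments $m(z)=\omega(W_z)$ are real and invariant under the twelve linear symmetries of $(\I,N)$. For $N=1,3,4$ we may thus write $m_N$ for their value on $\{N(z)=N\}$.
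\item[(b)] $\Re\omega([F]_k)=\omega([\Re F]_k)$.
\item[(c)] If $|F(s)|\le\frac12(1\pm\cos2\pi s)$, then $|\omega([F]_k)|\le\frac12(1\pm m_1\cos\pi k\delta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A weak-$*$ cluster point of suitable vector states attains the spectral edge. The rotation of order six of $(\I,N)$ is implemented by a metaplectic operator, and we average over its first six powers. Then we average $\omega(T)$ with $\omega(JT^*J)$, where $J$ is complex conjugation. Both operations preserve $\omega(G_h)$. They give (a) and (b), because $JW_{l,k}^*J=W_{l,-k}$ and $J[F]_kJ=[\bar F]_k$.

If $T$ is the translation by $-\delta k/2$, then $[F]_k=TFT$. By the Cauchy--Schwarz inequality, $|\omega([F]_k)|$ is at most the value of $\omega$ on the multiplication operator $\frac12(|F|(x+\delta k/2)+|F|(x-\delta k/2))$. This gives (c).
\end{proof}

Near $\delta=1$ a change of signs is useful. Let $\chi=1$ on $2\I$ and $\chi=-1$ elsewhere on $\I$. The operators $\chi(z)W_z$ satisfy \eqref{eq_comm} with $\eps$ in place of $\delta$. We put
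\[
n(z)=\chi(z)m(z),\qquad d(z)=1-n(z)\in[0,2],
\]
so that $n_1=-m_1$, $n_3=-m_3$, $n_4=m_4$ and $d_N=1-n_N$. We also need the signed theta function
\[
g_{\xi,y}(s)=\sum_{(l,k)\in\I}\chi(l,k)\,e^{-\frac{\pi s}2\left((l-k\xi)^2/y+k^2y\right)},\qquad g_h=g_{0,y_h}.
\]
Evaluating \eqref{eq_beta} at $0$ for odd $k$ and at $1/2$ for even $k$, we find
\begin{equation}\label{eq_g}
g_{\xi,y}(s)=\sqrt{\frac{2y}s}\sum_{j\in\Z}\sum_{k\text{ odd}}(-1)^j\cos(2\pi\xi jk)\Big(e^{-\frac{\pi y}2(4sj^2+k^2/s)}-e^{-\frac{\pi y}2(sk^2+4j^2/s)}\Big).
\end{equation}
In particular $g_{\xi,y}(1)=0$.

\begin{lemma}\label{lem_gauss}
For $\eps>0$ we have $\min\spec G\le g_{\xi,y}(1+2\eps)$.
\end{lemma}

\begin{proof}
The $W_z$ generate the universal $C^*$-algebra of the relations \eqref{eq_comm}; see \cite{GroLei04}. Hence $\chi(l,k)W_{l,k}\mapsto\rho\big(\sqrt{\eps/y}\,(l-k\xi,ky)\big)$ extends to a representation. The expectation of the image of $G$ in the vector $g_0$ is $g_{\xi,y}(\delta+\eps)$.
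\end{proof}

For a lattice $L$ of density one let $\theta_L(\alpha)=\sum_{v\in L}e^{-\pi\alpha|v|^2}$. We quote \cite[Theorem 1.2]{LuoWei24}.

\begin{theorem}[Luo \& Wei]
Let $\alpha\ge1$ and $\gamma>1$. Among all planar lattices of density one, the hexagonal lattice minimizes $\theta_L(\alpha)-\sqrt\gamma\,\theta_L(\gamma\alpha)$.
\end{theorem}

For $L=\sqrt\delta\,\L$ we have $g_{\xi,y}(\delta)=2\theta_L(2\delta)-\theta_L(\delta/2)=-\frac2\delta\big(\theta_L(2/\delta)-\delta\,\theta_L(2\delta)\big)$. Therefore
\begin{equation}\label{eq_LW}
g_{\xi,y}(\delta)\le g_h(\delta)\qquad(1<\delta\le2).
\end{equation}

\section{Moments of the Extremal States}\label{sec_moments}

We begin with consequences of positivity and symmetry alone.

\begin{lemma}\label{lem_pos}
The moments of $\omega_\pm$ satisfy the following inequalities.
\begin{enumerate}
\item[(a)] $m_1\le\big(2\cos\frac{\pi\eps}3\big)^{-1}$ if $\eps\le1$, and $n_N\le\big(2\cos\frac{\pi(1-N\eps)}3\big)^{-1}$ if $N\in\{1,3,4\}$ and $N\eps\le2$.
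\item[(b)] $(1-m_1)(1-m_3)\ge4m_1^2\cos^2(\pi\eps/2)$.
\item[(c)] $d(2z)\le4d(z)$. If $z=i(1,0)+j(\frac12,1)$ with integers $i,j\ge0$, then
\[
n(z)\cos(\pi\eps ij)\ge1-(i+j)^2d_1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose $z,z'$ with $N(z)=N(z')=N(z'-z)=N$ and $W_{-z}W_{z'}=e^{\pi i\delta N}W_{z'-z}$. If $3\vartheta\equiv\pi\delta N$ modulo $2\pi$, then $T=I+e^{i\vartheta}W_z+e^{-i\vartheta}W_{z'}$ satisfies $0\le\omega(T^*T)=3+6m_N\cos\vartheta$. For the first claim take $\vartheta=\pi+\pi\eps/3$. For the second take $\vartheta=\pi(N\eps-1)/3$ if $N=1,3$, and add $\pi$ to this angle if $N=4$.

(b) Let $T=I-W_{1,0}$ and $T'=e^{-\pi i\delta/2}W_{1/2,1}-e^{\pi i\delta/2}W_{1/2,-1}$. Then $\omega(T^*T)=2-2m_1$, $\omega(T'^*T')=2-2m_3$ and $\omega(T^*T')=-4im_1\sin(\pi\delta/2)$. Apply the Cauchy--Schwarz inequality.

(c) The function $V\mapsto(1-\Re\omega(V))^{1/2}$ is subadditive on products of unitary operators. Apply this to the operators $\chi(z)W_z$.
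\end{proof}

Next we use extremality.

\begin{lemma}\label{lem_m1}
For $\omega_+$ and all $\delta\ge1$ we have $m_1\ge0.408$. Moreover $m_3\le-0.117$ if $\delta\le1.05$, and $m_3\le0.108$ if $\delta\le1.3$. For $\omega_-$ and $\delta\ge1.3$ we have $-m_1\ge0.408$.
\end{lemma}

\begin{proof}
Let $f$ be a real unit vector supported on a long interval and of constant modulus there. Choose its signs so that $f(x)f(x+\delta)$ has the sign of $\pm\cos\pi(x+\delta/2)$. As the interval grows, $\langle W_zf,f\rangle$ tends to $0$ for $z=(l,0)\ne0$, to $\pm2/\pi$ for $z=(\frac12,1)$ and to $\mp2/(3\pi)$ for $z=(\frac32,1)$. For $z=(1,2)$ the limit has modulus at most $2/\pi$. These limits are even in $l$ and in $k$. Hence
\[
\pm\big(\omega_\pm(G_h)-1\big)\ge\tfrac8\pi q-\big(2+\tfrac8{3\pi}\big)q^3-\tfrac8\pi q^4-13q^7 .
\]
The left side is at most $\pm6(qm_1+q^3m_3)+6q^4+13q^7$, so
\begin{equation}\label{eq_m1}
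\pm(m_1+q^2m_3)\ge0.4244-0.475q^2-1.45q^3 .
\end{equation}
For $\delta\ge1.3$ the claims follow from $|m_3|\le1$.

Let $\delta\le1.3$ and $\omega=\omega_+$. Lemma \ref{lem_pos}(b) gives $m_3\le\mu(m_1)$ with $\mu(x)=1-4x^2\cos^2(\pi\eps/2)/(1-x)$. On the $\delta$-intervals $[1,1.05]$, $[1.05,1.2]$, $[1.2,1.3]$ the number $\mu(0.408)$ is at most $-0.117$, $0$, $0.108$, respectively. Evaluating $q$ at the left endpoints shows that $0.408+q^2\mu(0.408)$ is smaller than the right side of \eqref{eq_m1}. Since $x+q^2\mu(x)$ increases on $[-1,0.408]$, we get $m_1\ge0.408$. Then $m_3\le\mu(0.408)$.
\end{proof}

\begin{lemma}\label{lem_d}
Let $\omega=\omega_-$, $0<\eps\le0.3$ and $\bd=1-e^{-2\eps}$, so that $1.5\eps\le\bd\le2\eps$. Then
\[
d_1\le\bd\le\min(d_3,d_4),\qquad d_3-d_1\le3\bd,\qquad d(z)\le2N(z)\bd .
\]
\end{lemma}

\begin{proof}
Put $\gamma=e^{-\pi\eps/\sqrt3}$. Lemma \ref{lem_gauss} gives
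\[
-\sum_z\chi(z)q^{N(z)}d(z)\le-\sum_z\chi(z)q^{N(z)}(1-\gamma^{N(z)})\le6q(1+3q^2+15q^6)(1-\gamma).
\]
Every $z\neq0$ equals $2^jz'$ with $\chi(z')=-1$, and $d(z)\le4^jd(z')$. So the left side is at least $6q(1-4.001q^3)d_1$, and $d_1\le(1+3.8q^2)(1-\gamma)$. This is at most $\bd$, because
\[
\frac{\bd}{1-\gamma}-1\ge\Big(\frac{2\sqrt3}\pi-1\Big)e^{-2\eps}\ge3.8q^2 .
\]

For $N=3,4$ the concave function $\log\big(2\cos\frac{\pi(1-N\eps)}3\big)-2\eps$ is nonnegative at $\eps=0$ and $\eps=0.3$. Lemma \ref{lem_pos}(a) therefore yields $d_N\ge\bd$. Lemma \ref{lem_pos}(b) gives $2-d_3\ge(2-3d_1)\cos^2(\pi\eps/2)$, whence $d_3-d_1\le2d_1+\pi^2\eps^2/2\le3\bd$.

For the last claim, take $z$ as in Lemma \ref{lem_pos}(c), which we may by symmetry. Put $x=(i+j)^2\bd\le\frac43N(z)\bd$. We show $d(z)\le1.5x$. This is trivial if $x\ge4/3$. Otherwise $\pi\eps ij\le\pi x/6<0.7$, so $n(z)\ge\min\big(1-x,\,(1-x)/0.76\big)\ge1-1.5x$.
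\end{proof}

\section{Phase Functions and Sheared Lattices}\label{sec_shear}

In Sections \ref{sec_shear}--\ref{sec_near} we assume
\begin{equation}\label{eq_near}
0.65\le y\le1,\qquad \Big|\tfrac12-\sqrt{1-y^2}\Big|\le\xi\le\tfrac12,\qquad\xi>0 .
\end{equation}
We put $S=\sin^2\pi\xi\ge4\xi^2$ and $\sigma(u)=\sin^2(\pi\xi u)/S$. Then
\begin{equation}\label{eq_sigma}
\sigma(u)\le\max(1,u^2),\qquad\sigma(u)\le\tfrac{\pi^2}4u^2,\qquad\sigma(u)\le\sin^2\tfrac{\pi u}2\ \text{ for }|u|\le1 .
\end{equation}
Our estimates are expressed in terms of
\[
U=4S\sqrt{\pi/c}\;e^{-4b},\qquad M=8S\sqrt{\pi/c}\;e^{-b-p},\qquad\Omega=e^{-\frac{3\pi y}2(\delta-1/\delta)} .
\]
Note that $\Omega M=2e^{-p/4}U$ and $\Omega\le\delta^{-3\pi y}\le\delta^{-6}$.

A measurable function $h$ is \emph{admissible} if it is odd and $1$-periodic, and $0\le h(s)\le s$ on $[0,\frac12)$. For such $h$ we define
\[
h_k(s)=\sum_{i=1}^kh\big(s+\delta(i-\tfrac{k+1}2)\big),\qquad
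R_k(s)=\sum_{j\in\Z}(-1)^{jk}w(s-j)\,\sigma\big(k(s-j)-h_k(s)\big).
\]
Choose a real function $\varphi$ with $\varphi(s-\delta/2)-\varphi(s+\delta/2)=2\pi\xi h(s)$, by recursion from an interval of length $\delta$. Let $V$ be multiplication by $e^{i\varphi}$. Then $V^*[F]_kV=[Fe^{-2\pi i\xi h_k}]_k$.

Let $O$ run through the orbits of the rotation of order six in $\I\setminus\{0\}$, and put
\[
D_O=\sum_{(l,k)\in O}\big(e^{-cl^2-bk^2}-q^{N(O)}\big).
\]
We write $D_1,D_3,D_4$ for the orbits with $N=1,3,4$. Now \eqref{eq_beta} and Lemma \ref{lem_state}(b) give our basic identity
\begin{equation}\label{eq_master}
\Xi:=\omega(V^*GV)-\omega(G_h)=\sum_OD_O\,m(O)+\sum_{k\ge1}\Xi_k,
\end{equation}
where
\[
\Xi_k=2\,\omega\big([\Re(\beta_ke^{-2\pi i\xi h_k})-\beta_k^0]_k\big)=-Ue^{-b(k^2-4)}\,\omega([R_k]_k).
\]
If $\Xi>0$ for $\omega_+$ and some $h$, then $B(\L)>B(\L_h)$. If $\Xi<0$ for $\omega_-$ and some $h$, then $A(\L)<A(\L_h)$.

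We record a crude bound. Since $|h_k|\le k/2$, we have $|R_k(s)|\le k^2\sum_jw(s-j)(|s-j|+\frac12)^2$ for $k\ge2$. For $p\ge\pi$ the terms of this sum, ordered by $|s-j|$, are at most $0.493$, $0.456$, $0.098$, $0.004,\dots$ For $p<\pi$ we bound the sum by the corresponding integral plus twice the maximum of the summand. Thus
\begin{equation}\label{eq_Rk}
|R_k|\le1.06\,k^2\quad(p\ge\pi),\qquad|R_k|\le1.75\,(\pi/p)^{3/2}k^2\quad(p\le\pi).
\end{equation}

The next lemma provides a phase for which shearing simply multiplies $\beta_1^0$ by a constant greater than one.

\begin{lemma}\label{lem_phase}
There is a smooth admissible function $h^*$ such that
\[
\Re\big(\beta_1e^{-2\pi i\xi h^*}\big)=(1+\kappa)\beta_1^0\qquad\text{with a constant}\quad\kappa\ge S/\sinh^2(p/2).
\]
It satisfies $|h^*|\le1.05/(\pi\cosh c)$ and $-1.28\le(h^*)'\le1$. If $\eps\le0.3$ and $0\le t\le\frac12$, then $h^*(t-\frac\eps2)+h^*(t+\frac\eps2)\ge0$.
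\end{lemma}

\begin{proof}
Let $\theta_2(\zeta)=\sum_{l\in\Z+1/2}e^{-cl^2+2il\zeta}$. Let $\tilde\theta_2$ and $\tilde\theta_3$ be the sums of $e^{-2cl^2+2il\zeta}$ over $\Z+\frac12$ and over $\Z$. Splitting the double sum according to parity gives the classical identity
\[
\theta_2(u)\theta_2(v)=\tilde\theta_2(u+v)\tilde\theta_3(u-v)+\tilde\theta_2(u-v)\tilde\theta_3(u+v).
\]
In particular $\theta_2(\zeta)\theta_2(0)=2\tilde\theta_2(\zeta)\tilde\theta_3(\zeta)$. Take $u=\pi s$, $v=-ic\xi$ and $\zeta=u+v$, so that $\beta_1(s)=e^{-b-c\xi^2}\theta_2(\zeta)$. The two identities give
\[
\Re\frac{\theta_2(\zeta)\,\tilde\theta_3(\bar\zeta)}{\tilde\theta_3(\zeta)}=\frac{\theta_2(u)\theta_2(v)}{\theta_2(0)} .
\]
Hence $h^*=(\pi\xi)^{-1}\arg\tilde\theta_3(\zeta)$ has the required property, with $1+\kappa=\beta_1(0)/\beta_1^0(0)$. By \eqref{eq_beta} and the product formula,
\[
1+\kappa=\prod_{j\text{ odd},\,j>0}\big(1+S/\sinh^2(jp/2)\big).
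\]

The product formula for $\tilde\theta_3$ shows that
\[
h^*(s)=\frac1{\pi\xi}\int_{E_0}K_\alpha(2\pi s)\,d\alpha,\qquad K_\alpha(\phi)=\partial_\alpha\arg(1+\alpha e^{i\phi})=\frac{\sin\phi}{|1+\alpha e^{i\phi}|^2}.
\]
Here $E_0\subset[0,0.208]$ is the union of the intervals $[e^{-2c(j+\xi)},e^{-2c(j-\xi)}]$ over odd $j>0$. Its measure is $\sinh(2c\xi)/\sinh2c\le\xi/\cosh c\le0.4\xi$. We have $K_\alpha\ge0$ on $[0,\pi]$ and $|K_\alpha|\le(1-\alpha^2)^{-1}\le1.05$. The derivative
\[
K_\alpha'(\phi)=\frac{(1+\alpha^2)\cos\phi+2\alpha}{|1+\alpha e^{i\phi}|^4}
\]
has modulus at most $|1+\alpha e^{i\phi}|^{-2}\le1.6$. It is at most $1$ if $\cos\phi\ge0$, and at most $2\alpha(1-\alpha)^{-4}\le1.06$ otherwise. This proves the bounds and admissibility.

Finally, $K_\alpha(\phi-\pi\eps)+K_\alpha(\phi+\pi\eps)$ has the sign of $\sin\phi\,\big((1+\alpha^2)\cos\pi\eps+2\alpha\cos\phi\big)$, and $\cos0.3\pi>2\alpha$.
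\end{proof}

For $h=h^*$ we thus have
\begin{equation}\label{eq_Xi1}
\Xi_1=4\kappa\sum_{l=1/2,\,3/2,\dots}e^{-b-cl^2}\,m(l,1).
\end{equation}

\section{Dilated Lattices}\label{sec_dilation}

By symmetry, the numbers $D_O$ are of second order in $y-y_h$. Condition \eqref{eq_near} lets us compare them with the shear terms. Write $y=y_he^{-r}$ and $\eta=\sinh r\in[-0.1444,0.291]$. The function
\[
E(x)=\frac{2e^x+4e^{-x/2}-6}{x^2}=\int_0^1(1-u)\big(2e^{ux}+e^{-ux/2}\big)\,du
\]
is convex on $\R$ and increasing on $[-1.5,\infty)$. It satisfies $|E'|\le E$ and $E>1.25$. For an orbit with $N\ge3$ we put $\nu=aN$ and
\[
\bar D_O=q^N\eta^2\big(\nu^2E(x_O)-2.93\nu\big),
\]
where $x_O=\nu\eta$ for $N=3$, $x_O=-\nu\eta$ for $N=4$, and $x_O=\nu|\eta|$ for $N\ge7$.

\begin{lemma}\label{lem_D}
We have $0\le D_O\le\bar D_O$ if $N\ge3$, and $D_1\ge0$ if $\delta\ge1.3$. For $1\le\delta\le1.3$,
\[
D_1\ge-0.5\,U,\qquad\bar D_3\le\Omega M,\qquad\bar D_4\le0.2\,U,
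\]
\[
\sum_{N(O)\ge7}\bar D_O\le0.014\,U,\qquad\sum_{N(O)\ge7}2N(O)\bar D_O\le0.32\,\delta^{-6}M .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: general bounds.} On an orbit we have $cl^2+bk^2=\nu(\cosh r+\eta\cos\vartheta_z)$, where $\vartheta_z$ takes each of three values $\vartheta$, $\vartheta\pm2\pi/3$ twice. Here $\vartheta=0$ for $N=1,4$ and $\vartheta=\pi$ for $N=3$. So
\[
D_O=e^{-\nu\cosh r}\Big(\sum_{z\in O}\big(e^{-\nu\eta\cos\vartheta_z}-1\big)-6\big(e^{\nu(\cosh r-1)}-1\big)\Big).
\]
By Taylor expansion, the sum lies between $\frac32(\nu\eta)^2-\frac14|\nu\eta|^3$ and $x_O^2E(x_O)$. The subtracted term is at least $2.93\nu\eta^2$, and it is at most $3.09\nu\eta^2$ if $\nu\le2.358$. This gives $D_O\le\bar D_O$ and
\begin{equation}\label{eq_Dlow}
D_O\ge-e^{-\nu\cosh r}\nu\eta^2\,(3.09-1.5\nu+0.073\nu^2)\qquad(\nu\le2.358).
\end{equation}
The last bracket is negative at $\nu=2.35$. So for this $\nu$ and any $\vartheta$, the mean of $e^{-\nu(\cosh r+\eta\cos\vartheta_z)}$ is at least $e^{-\nu}$. By Jensen's inequality the same holds for all larger $\nu$. This proves the claims on signs.

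\emph{Step 2: comparison of $\eta$ and $\xi$.} From now on $\delta\le1.3$. With $v=\sqrt{1-y^2}$ we have $\eta=(4v^2-1)/(4\sqrt3y)$, and $S\ge\cos^2\pi v$ by \eqref{eq_near}. Euler's product shows that $\log\big(\cos\pi v/(1-4v^2)\big)$ is concave in $v^2$. From its values at $v^2=0$ and $v^2=0.5775$ we see that it is at least $-1.016v^2$. Using $v^2\le1.81-1.8y$ we obtain
\[
\frac{q^3\eta^2}U\le X:=\frac{\exp\big(3.68-3.657y-2\pi\delta(y_h-y)\big)}{192\,y^2\sqrt{2y/\delta}} .
\]
The function $X/\delta$ is log-convex in each variable. Its values at the four corners of $[1,1.3]\times[0.65,1]$ show that $X\le0.0103\,\delta$.

\emph{Step 3: the orbits with $N\ne3$.} The positive part of the bracket in \eqref{eq_Dlow} is at most $1.2\max(2.323-\nu,0)$ for $\pi/\sqrt3\le\nu\le2.358$. Hence
\[
-D_1/U\le\max_{a}\ 0.0103\cdot1.2\,\tfrac{\sqrt3}\pi\,a^2e^{2a}(2.323-a)<0.5,
\]
the maximum over $a\ge\pi/\sqrt3$ being attained near $a=1.99$.

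For $N=4$ we have $x_O\in[-2.75,1.362]$, so $E(x_O)\le2.07$. Thus $\bar D_4/U\le0.0103\,\delta q(33.12a^2-11.72a)$. This increases with $\delta$ and is less than $0.2$ at $\delta=1.3$.

For $N\ge7$ we use $\bar D_O/U\le0.0103\,\delta q^{N-3}\nu^2E(\nu|\eta|)$. By $|E'|\le E$ this bound decreases with $\delta$. So does its product with $\delta^6U/M=\frac12\delta^6e^{\pi y(2/\delta-3\delta/2)}$, whose logarithmic derivative is at most $9/\delta-4.08/\delta^2-6.6<0$. It remains to take $\delta=1$. There $\sum2N\bar D_O\le0.191\,U$, of which the two orbits with $N=7$ contribute $0.181\,U$. If $y\le\frac34$, then $U\le1.63M$. If $y\ge\frac34$, then $|\eta|\le0.1444$, the sum is at most $0.083\,U$, and $U\le2.41M$. Both claims follow.

\emph{Step 4: the orbit with $N=3$.} We have $\bar D_3/(\Omega M)\le\frac12Xe^{p/4}f$, where $f=\nu^2(E(x)-c_0)$, $x=\nu\eta\in[-1.03,2.06]$ and $c_0=2.93/\nu\ge0.414$. Now
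\[
\delta\,\partial_\delta\log(Xe^{p/4}f)=\frac52-2\pi\delta(y_h-y)-\frac p4+\frac{c_0+xE'(x)}{E(x)-c_0}\ge2.5-2.55+0.1>0,
\]
where we used $0\le E'\le\frac14$ for $x\le0$. So we may take $\delta=1.3$.

As functions of $y$, $f$ is convex and $Xe^{p/4}$ is log-convex. On each of the intervals $[0.65,y_h]$ and $[y_h,1]$ we use $f\le f_0e^{f/f_0-1}$, where $f_0$ is the value of $f$ at the endpoint different from $y_h$. The resulting majorant of $\frac12Xe^{p/4}f$ is log-convex. Its endpoint values are below $0.95$ and $0.96$ on the first interval, and below $0.80$ and $0.99$ on the second.
\end{proof}

\section{Comparison with the Hexagonal Lattice}\label{sec_near}

We now determine the sign of $\Xi$ under the assumption \eqref{eq_near}.

\begin{proposition}\label{prop_large}
If $\delta\ge1.3$, then $B(\L)>B(\L_h)$ and $A(\L)<A(\L_h)$.
\end{proposition}

\begin{proof}
Take $h=h^*$ and $\omega=\omega_\pm$. Since $c\ge2.04$, equation \eqref{eq_Xi1} and Lemma \ref{lem_m1} give
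\[
\pm\Xi_1\ge(0.408-0.017)M_1=0.391M_1,\qquad M_1=\frac{4Se^{-b-c/4}}{\sinh^2(p/2)} .
\]
Also $\pm D_1m_1\ge0$. We show that the remaining terms of \eqref{eq_master} are smaller than $0.391M_1$ in total.

Without the phase, $\Xi_2$ would equal $-Pm_3+\sum_{l\ge1}P_l\,m(l,2)$, where
\[
P=2e^{-4b}(1-e^{-4c\xi^2}),\qquad P_l=4e^{-4b-cl^2}\big(e^{-4c\xi^2}\cosh4cl\xi-1\big).
\]
Here $P_l\ge0$, because $x^{-2}\log\cosh x$ decreases and $\cosh2c\ge e^c$. Moreover $\sum P_l\le P$, because $\beta_2(0)\le\beta_2^0(0)$ by \eqref{eq_beta}. Together with $D_3m_3$, these terms therefore have modulus at most $\max(2P,\bar D_3)$. From $\cos^2\pi\xi\le e^{-\pi^2\xi^2}$ we get $2P\le4Se^{-4b}\max(1,4c/\pi^2)$.

To estimate the effect of the phase, let $\theta_3=\sum_{l\in\Z}e^{-cl^2}$. The mean of $l$ with respect to the weights $e^{-c(l-u)^2}$ increases with $u$ and equals $1$ at $u=1$. It is at most $u$ for $0\le u\le\frac12$, since the total weight decreases there. Hence
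\[
|\Im\beta_2|\le e^{-4b}\sum_{l\in\Z}l\,e^{-c(l-2\xi)^2}\le4\xi\theta_3e^{-4b},\qquad|\beta_2|\le\theta_3e^{-4b}.
\]
The phase $\psi=2\pi\xi h_2$ satisfies $|\psi|\le4.2\xi/\cosh c$. It changes $\Xi_2$ by at most
\[
\sup\big(2|\Im\beta_2||\psi|+|\beta_2|\psi^2\big)\le Se^{-4b}\,\theta_3\Big(\frac{8.4}{\cosh c}+\frac{4.41}{\cosh^2c}\Big)=:Se^{-4b}f_1(c).
\]
For $k\ge3$, \eqref{eq_Rk} gives $|\Xi_k|\le1.75(\delta/1.3)^{3/2}k^2e^{-b(k^2-4)}U$. The orbits with $N\ge4$ contribute at most $\sum\bar D_O$.

Fix $\xi$ and $y$. Each of these majorants has logarithmic derivative in $\delta$ at most $-3+2.5/\delta$. For $\bar D_O$ this follows from $\nu\ge7.07$, $|\eta|\le0.291$, $E>1.25$ and $|E'|\le E$. The logarithmic derivative of $M_1$ is at least $-1.97+2/\delta$, which is larger. So it suffices to compare at $\delta=1.3$.

At $\delta=1.3$ we have $\bar D_3\le\Omega M\le4Se^{-4b}$. By Lemma \ref{lem_D} the sum of the majorants is at most
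\[
Se^{-4b}f_2(c)+(0.2+0.014+0.021)U,\qquad f_2(c)=4\max(1,4c/\pi^2)+f_1(c).
\]
The function $f_2$ is convex. For $y\le0.85$ we find $f_2\le5.96$ and $Se^{-4b}\le0.054M$. For $y\ge0.85$ we find $f_2\le7.1$ and $Se^{-4b}\le0.037M$. Also $U\le0.216M$, so the total is at most $0.373M$. Finally, the two expressions for $\beta_1^0(0)$ in \eqref{eq_beta} give
\[
\frac{M_1}M\ge\frac{1-2e^{-p}}{1.017\,(1-e^{-p})^2}\ge0.98 .
\]
As $0.373<0.98\cdot0.391$, we conclude that $\pm\Xi>0$.
\end{proof}

For the upper bound near the critical density, the gain from $h^*$ is too small, and we enlarge the phase.

\begin{proposition}\label{prop_upper}
If $1\le\delta\le1.3$ and $y\ge0.72$, then $B(\L)>B(\L_h)$.
\end{proposition}

\begin{proof}
Let $\omega=\omega_+$. We have $p\ge3.47$, and $p\ge4.3$ if $\delta\le1.05$. We use the following constants.
\[
\begin{array}{c|cccc}
\delta&[1,1.05]&[1.05,1.1]&[1.1,1.2]&[1.2,1.3]\\\hline
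s_0&0.238&0.230&0.193&0.118\\
\gamma&1.19&1.48&1.41&1.35
\end{array}
\]
With $C_0=\cos\pi s_0$ they satisfy
\begin{equation}\label{eq_table}
\frac{1-0.408\cos\pi\eps}2\le0.408\,C_0,\qquad0.995\cdot0.408\,\frac{e^{3b}w(1-s_0)}{C_0}\ge\gamma .
\end{equation}
The first inequality is checked at the right endpoint. The second is checked at the left endpoint with $y=0.72$, since $e^{3b}w(1-s_0)=\exp\big(\pi y(3\delta/2-2(1-s_0)^2/\delta)\big)$ increases in $\delta$ and $y$.

\emph{Step 1: the choice of $h$.} Let $0\le s<\frac12$ and $C=\cos\pi s$. By Poisson summation and the product formula, $\Theta(s)=\sum_{j\text{ odd}}w(s-j)$ is a product of positive, decreasing, affine functions of $C$. Hence $\Psi(C)=\Theta(s)/C$ is convex, and $\Psi'\le-\Psi/C$. Let $\alpha_0-\alpha_1C$ be the tangent of $0.995\Psi$ at $C_0$. Then $\alpha_1>0$ and $\alpha_0\ge1.99\,\Psi(C_0)\ge1.99\,\Theta(0)$.

The value $R_1(s)$ depends only on the number $h(s)$, and does so continuously. For $h(s)=s$ we get
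\[
-R_1(s)=\Gamma(s):=\sum_j(-1)^{j+1}w(s-j)\sigma(j)\ge0.995\,\Theta(s)\ge\alpha_0C-\alpha_1C^2 .
\]
Here we used $\sigma(\pm1)=1$, $\sigma(j)\le j^2$ and $4e^{-2p}<0.004$. For $h(s)=h^*(s)$, Lemma \ref{lem_phase} and the product formula for $\theta_2$ give
\[
-R_1(s)=\Gamma(0)\,\theta_2(\pi s)/\theta_2(0)\le\Gamma(0)\,C\le1.01\,\Theta(0)\,C\le\alpha_0C .
\]
Let $h(s)$ be the largest number in $[h^*(s),s]$ for which $-R_1(s)\le\alpha_0C$. This defines an admissible function with $|R_1(s)+\alpha_0\cos\pi s|\le\alpha_1\cos^2\pi s$ almost everywhere on $\R$. By Lemma \ref{lem_state}(c) and Lemma \ref{lem_D},
\[
\frac{\Xi_1+D_1m_1}U\ge e^{3b}\Big(\alpha_0m_1-\alpha_1\frac{1-m_1\cos\pi\eps}2\Big)-0.5\,m_1 .
\]
By \eqref{eq_table} we have $e^{3b}\alpha_0>0.5$, so the right side increases with $m_1$. Inserting $m_1\ge0.408$ and \eqref{eq_table}, we get
\begin{equation}\label{eq_gain}
\Xi_1+D_1m_1\ge(\gamma-0.204)\,U .
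\end{equation}

\emph{Step 2: a bound for $R_2$.} We claim that $0\le R_2\le K$, where $K=1.27$ if $\delta\le1.05$ and $K=1.51$ otherwise. As $R_2$ is even and periodic, let $0\le s\le\frac12$. Then $R_2(s)=\sum_jw(s-j)\sigma(Z-2j)$, where $Z$ is the sum of the two numbers $u-h(u)$ with $u=s\pm\delta/2$. Each of these lies between $u$ and the integer nearest to $u$. We apply \eqref{eq_sigma} in three cases. In each case the terms with $|j|\ge2$ contribute less than $0.005$.
\begin{itemize}
\item If $s\le0.15$, then $2s-\frac12\le Z\le1$. The majorant of the terms $j=\pm1$ is convex in $Z$. Checking both endpoints, the terms with $|j|\le1$ sum to at most $1+4.84w(0.85)+3.24w(1)$.
\item If $0.15\le s\le0.35$, then $2s\le Z\le1$. The sum is at most $w(0.15)+1.69w(0.65)+9w(1.15)$.
\item If $s\ge0.35$, then $s+0.35\le Z\le1.15$. The sum is at most $1.15^2\big(w(0.35)+w(0.5)\big)+10w(1.35)$.
\end{itemize}
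Inserting $p=4.3$ and $p=3.47$ proves the claim.

\emph{Step 3: conclusion.} Since $|R_2-K/2|\le K/2$, we have $\Xi_2\ge-UK(1+m_3)/2$. Also $0\le D_3\le2e^{-p/4}U$. Therefore
\[
-\frac{\Xi_2+D_3m_3}U\le K\,\frac{1+m_3}2+2e^{-p/4}\max(-m_3,0).
\]
The right side is convex in $m_3$. On the range allowed by Lemma \ref{lem_m1} it is at most $0.69$ if $\delta\le1.05$, and at most $0.85$ in general. The orbits with $N\ge4$ contribute at most $0.214\,U$ in modulus. By \eqref{eq_Rk}, the terms with $k\ge3$ contribute at most $0.034\,U$. With \eqref{eq_gain} we obtain $\Xi\ge(\gamma-1.15)U$ for $\delta\le1.05$, and $\Xi\ge(\gamma-1.31)U$ otherwise. Both are positive.
\end{proof}

The lower frame bound tends to zero as $\delta\to1$. So in the remaining case every error has to be of order $\eps$.

\begin{proposition}\label{prop_lower}
If $1<\delta\le1.3$, then $A(\L)<A(\L_h)$.
\end{proposition}

\begin{proof}
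Take $\omega=\omega_-$ and $h=h^*$. We have $\pi\le p\le2\pi$. For odd $k$ put $s_k=0$ and $z_k=(\frac12,k)$. For even $k$ put $s_k=\frac12$ and $z_k=(0,k)$. We compare $\Xi_k$ with
\[
\Xi_k^\circ=-Ue^{-b(k^2-4)}R_k(s_k)\chi(z_k).
\]

\emph{Step 1: the main term.} Since $h_k(s_k)=0$, we have $\sum_k\Xi_k^\circ=g_{\xi,y}(\delta)-g_{0,y}(\delta)$. By \eqref{eq_g} this equals
\[
8S\sqrt{\pi/c}\sum_{j\ge1}\ \sum_{k\ge1\text{ odd}}(-1)^{j+1}\sigma(jk)\big(e^{-4bj^2-pk^2/4}-e^{-bk^2-pj^2}\big).
\]
The term $j=k=1$ is $-(1-\Omega)M$. In general the quotient of the two exponentials is $\Omega^{(4j^2-k^2)/3}$. So the term $(j,k)$ has modulus at most
\[
\tfrac13j^2k^2|4j^2-k^2|\,e^{-p(4j^2+k^2-5)/4}\,(1-\Omega)M .
\]
For $(j,k)=(1,3)$ the larger exponential provides an additional factor $\Omega$, and $15\Omega e^{-2p}<0.006$. The other factors sum to less than $0.002$. Hence
\begin{equation}\label{eq_main}
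\sum_k\Xi_k^\circ\le-0.99(1-\Omega)M .
\end{equation}

\emph{Step 2: the functions $R_k$ near $s_k$.} Let $0\le t\le\frac12$ and $\tau=kt-h_k(s_k+t)$. Then
\[
R_k(s_k+t)=\sum_{u\in\Z+s_k}\pm\,w(u-t)\,\sigma(ku-\tau),
\]
with sign $(-1)^u$ for odd $k$ and sign $+$ for even $k$. The function $h_k$ vanishes on $\frac12\Z$. Lemma \ref{lem_phase} therefore gives
\[
0\le\tau\le k\big(t+1.28\min(t,\tfrac12-t)\big)\le0.81\,k\sin\pi t,\qquad\text{and }\ \tau\le2t\ \text{ if }k=2 .
\]
For $u>0$ write $w_\pm=w(u\mp t)$. We pair the indices $\pm u$ and subtract the value at $t=0$. Up to sign this leaves
\begin{equation}\label{eq_pair}
(w_++w_--2w(u))\,\sigma(ku)+2w_-\cos(2\pi\xi ku)\,\sigma(\tau)+(w_+-w_-)\big(\sigma(ku-\tau)-\sigma(ku)\big).
\end{equation}
The last factor has modulus $\big(\sigma(\tau)\sigma(2ku-\tau)\big)^{1/2}\le\pi ku\tau$. Since $w'''<0<w''''$ on $[1,\infty)$, we have
\begin{equation}\label{eq_diff}
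0\le w_+-w_-\le2t\,w(u-\tfrac12),\qquad0\le w_++w_--2w(u)\le4t^2w(u-\tfrac12)\qquad(u\ge\tfrac32).
\end{equation}
We also use $2t\le\sin\pi t$ throughout.

Let $k\ge3$. We list bounds in units of $k^2\sin^2\pi t$.
\begin{itemize}
\item The term $u=0$ is at most $1.62$, by \eqref{eq_sigma}.
\item For $u=\frac12$ the three parts of \eqref{eq_pair} are at most $0.79$, $1.48$ and $2.74$ in modulus, by $|w''|\le2p$ and $|w'|\le2.151$.
\item For $u=1$ they are at most $1.41$, $0.15$ and $2.33$, by $0\le w''\le0.893p$ on $[\frac12,\infty)$ and $w_+-w_-\le4t\,w(\frac12)$.
\item By \eqref{eq_diff}, the pairs with $u\ge\frac32$ give at most $0.27$ for even $k$ and $0.01$ for odd $k$.
\end{itemize}
For odd $k$ we also have $|R_k(0)|\le0.087k^2$. Put $F_k(s)=\cos\pi s$ for odd $k$ and $F_k=1$ for even $k$. Then
\begin{equation}\label{eq_R3}
|R_k-R_k(s_k)F_k|(s_k+t)\le5.7\,k^2\sin^2\pi t\qquad(k\ge3).
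\end{equation}

For $k=2$ we need the sharper estimate
\begin{equation}\label{eq_R2}
|R_2(\tfrac12+t)-R_2(\tfrac12)|\le2P_0\sin^2\pi t,\qquad P_0=2e^{-p/4}\le R_2(\tfrac12).
\end{equation}
By \eqref{eq_pair} and \eqref{eq_diff}, the pairs with $u\ge\frac32$ contribute between $-4.8e^{-3p/4}$ and $9.3e^{-3p/4}$ times $P_0\sin^2\pi t$. The pair $u=\frac12$ is $P=w_+\sigma(1-\tau)+w_-\sigma(1+\tau)$. Since $\sigma(1-\tau)\sigma(1+\tau)=(1-\sigma(\tau))^2$ and $\sigma(\tau)\le\sin^2\pi t$, the inequality of the means gives
\[
P/P_0\ge e^{-pt^2}\cos^2\pi t\ge(\cos^2\pi t)^{1+p/\pi^2}\ge1-(1+p/\pi^2)\sin^2\pi t .
\]
As $1+p/\pi^2+4.8e^{-3p/4}<2$, the lower estimate in \eqref{eq_R2} follows.

For the upper estimate we use $\sigma(1-\tau)\le1$ and
\[
\sigma(1-\tau)+\sigma(1+\tau)=2+2\cos(2\pi\xi)\sigma(\tau)\le2+2\tau^2 .
\]
These give $P\le w_++w_-+2\tau^2w_-$, and $2\tau^2w_-\le4t^2e^{-pt}P_0\le0.406P_0\sin^2\pi t$. By \eqref{eq_diff} and Poisson summation,
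\[
w_++w_--P_0\le\sum_{u\in\Z+1/2}\big(w(u-t)-w(u)\big)=4\sqrt{\pi/p}\,\sum_{l\ge1}(-1)^{l+1}e^{-cl^2}\sin^2\pi lt .
\]
So it remains to see that
\[
2.001\sqrt{\pi/p}\;e^{p/4-\pi^2/p}+0.406+9.3e^{-3p/4}\le2 .
\]
The first term increases in $p$ and the last decreases. On $[\pi,4.5]$, $[4.5,5.5]$ and $[5.5,2\pi]$ this gives the bounds $1.87$, $1.72$ and $1.98$. Thus \eqref{eq_R2} holds. By symmetry, \eqref{eq_R3} and \eqref{eq_R2} extend to all real $t$.

\emph{Step 3: the errors $\Xi_k-\Xi_k^\circ$.} We have $\omega([F_k]_k)=\chi(z_k)(1-d(z_k))$. If $|F(s_k+t)|\le\sin^2\pi t$, then Lemma \ref{lem_state}(c) gives $|\omega([F]_k)|\le d_1/2+n_1\sin^2(\pi k\eps/2)$. We now apply Lemma \ref{lem_d}.

For $k=1$, \eqref{eq_Xi1} shows that $\Xi_1-\Xi_1^\circ$ is $|\Xi_1^\circ|\le(1+10^{-9})M$ times the mean of $d(l,1)$ with weights $e^{-cl^2}$. Since $3e^{-2c}\le3e^{-\pi\delta}\le0.244\,\delta^{-6}$,
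\[
\Xi_1-\Xi_1^\circ\le\big(d_1+0.25\,\delta^{-6}\bd\,\big)M .
\]
For $k=2$, \eqref{eq_R2} and $UP_0=\Omega M$ give
\[
\Xi_2-\Xi_2^\circ\le\big(-d_3+d_1+2n_1\sin^2\pi\eps\big)\,\Omega M .
\]
For $k\ge3$, \eqref{eq_R3} and $\eps\le\bd/1.5$ give
\[
\Xi_k-\Xi_k^\circ\le Ue^{-b(k^2-4)}\Big(5.7k^2\big(\tfrac12+\tfrac{\pi^2}6k^2\eps\big)+2N(z_k)|R_k(s_k)|\Big)\bd .
\]
Here $Ue^{-5b}=\frac12e^{-\pi y(4\delta-2/\delta)}M\le0.00843\,\delta^{-6}e^{-6\eps}M$. For $k=3$ the bracket is at most $68.1e^{6\eps}$. The terms with $k\ge4$ add less than $0.005\,\delta^{-6}\bd M$. So
\[
\sum_{k\ge3}(\Xi_k-\Xi_k^\circ)\le0.58\,\delta^{-6}\bd M .
\]

\emph{Step 4: conclusion.} By \eqref{eq_LW} and Lemmas \ref{lem_d} and \ref{lem_D},
\begin{align*}
\sum_OD_O\,m(O)&=n_1\big(g_{0,y}(\delta)-g_h(\delta)\big)+\sum_O\chi(O)D_O\big(d_1-d(O)\big)\\
&\le(d_3-d_1)\,\Omega M+0.32\,\delta^{-6}\bd M .
\end{align*}
The unknown moment $d_3$ cancels when we add this to \eqref{eq_main} and the bounds of Step 3. We are left with
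\[
\Xi/M\le-(1-\Omega)(n_1-0.01)+2\Omega\,n_1\sin^2\pi\eps+\Omega\,d_1+1.2\,\delta^{-6}\bd,
\]
where the nonnegative term $\Omega d_1$ has been kept as a reserve. The right side increases with $\Omega$ and decreases with $n_1=1-d_1$. So we may put $\Omega=\delta^{-6}$ and $n_1=e^{-2\eps}$. We use $e^{2\eps}-1\le2\eps+2.48\eps^2$ and $\delta^6-1\ge6\eps+15\eps^2+20\eps^3$ to get
\[
\delta^6e^{2\eps}\,\Xi/M\le-0.98(\delta^6-1)+2\pi^2\eps^2+2.2(e^{2\eps}-1)\le-\eps\,(1.48-10.5\eps+19.6\eps^2).
\]
The quadratic has negative discriminant. Hence $\Xi<0$.
\end{proof}

\section{Lattices with a Short Vector}\label{sec_far}

We drop the assumption \eqref{eq_near}. For the remaining lattices, explicit trial states are good enough.

\begin{proposition}\label{prop_far}
Let $\L$ contain a primitive vector of squared length $1/(\delta Y)$.
\begin{enumerate}
\item[(a)] If $Y\ge1.3537$, or if $Y\ge1.176$ and $\delta\le1.3$, then $B(\L)>B(\L_h)$.
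\item[(b)] If $Y\ge1.3537$ and $\delta>1$, then $A(\L)<A(\L_h)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We parametrize $\L$ with $y=Y$. Testing $G$ with functions of small support gives
\[
\max\spec G\ge\beta_0(0)\ge1+2e^{-c},\qquad\min\spec G\le\beta_0(\tfrac12)=\sum_{l\in\Z}(-1)^le^{-cl^2}.
\]
By the product formula, the last sum decreases with $Y$. On the other hand, $\pm(\omega_\pm(G_h)-1)\le q(\pm6m_1+7q^2)$.

(a) By Lemma \ref{lem_pos}(a), for $\delta\le2$ it suffices to show
\[
2e^{a-c}>3/\cos(\pi\eps/3)+7q^2 .
\]
The left side is at least $2e^{0.478\delta}$ if $Y\ge1.176$, and at least $2e^{0.6534\delta}$ if $Y\ge1.3537$. The right side is log-convex in $\delta$, with values below $3.19$, $3.22$ and $6.01$ at $\delta=1$, $1.3$ and $2$. Comparing at these points proves the inequality. For $\delta\ge2$ we use $m_1\le1$ instead.

(b) Let first $\delta\ge1.24$. Then
\[
(1-\min\spec G)/q\ge2e^{0.6534\delta}(1-e^{-3.48\delta})>4.43 .
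\]
For $\delta\le2$, Lemma \ref{lem_pos}(a) gives $6n_1+7q^2<4.37$. For $\delta\ge2$ the two numbers can be replaced by $7.3$ and $6.01$.

Now let $0<\eps\le0.24$ and $s=1+2\eps$. We use Lemma \ref{lem_gauss}. The terms $j=0$, $k=\pm1$ of \eqref{eq_g} sum to
\[
\Phi(Y,\eps)=2\sqrt{2Y/s}\,\big(e^{-\lambda/s}-e^{-\lambda s}\big),\qquad\lambda=\pi Y/2 .
\]
We estimate the other terms as in Step 1 of the previous proof. Relative to $\Phi$, those with $|j|=|k|=1$ contribute at most $6e^{-\lambda(s+3/s)}<0.0035$, and the rest less than $0.0002$. With $x=\lambda(s-1/s)$ we have
\[
Y\partial_Y\log\Phi=\frac12-\frac\lambda s+\frac x{e^x-1}<0,
\]
because $\lambda/s>\frac32$ for $s\le1.41$, while $\lambda/s>1$ and $x>1.4$ for $s\ge1.41$. Hence
\[
\min\spec G\le1.004\,\Phi(1.3537,\eps).
\]
The right side is concave in $\eps$, since $s^{-1/2}e^{-\lambda/s}$ is concave and $s^{-1/2}e^{-\lambda s}$ is convex on $[1,1.48]$. Its tangents at $\eps=0$, $0.06$ and $0.18$ give
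\begin{equation}\label{eq_tangents}
\min\spec G\le\min\big(3.36\,\eps,\ 0.0205+2.653\,\eps,\ 0.1285+1.712\,\eps\big).
\end{equation}

For the hexagonal lattice, Lemma \ref{lem_pos}(a) gives $\omega_-(G_h)\ge H(\eps)+\Sigma$, where
\[
H(\eps)=1-\frac{3q}{\cos\frac{\pi(1-\eps)}3}-\frac{3q^3}{\cos\frac{\pi(1-3\eps)}3}-\sum_{\substack{\chi(z)=-1\\N(z)\ge7}}q^{N(z)},\qquad\Sigma=\sum_{z\in2\I\setminus\{0\}}q^{N(z)}n(z).
\]
Each subtracted term is log-convex, so $H$ is concave. We compute
\[
H(0)<-0.0042,\qquad H(0.03)>0.1018,\qquad H(0.11)>0.3186,\qquad H(0.24)>0.5439 .
\]
By Lemmas \ref{lem_pos}(c) and \ref{lem_d} we have $n_4\ge1-8\eps$ and $n(z)\ge\max(-1,1-4N(z)\eps)$. Together with $g_h(1)=0$ this yields
\[
\Sigma\ge-H(0)-0.066\,\eps\qquad\text{and}\qquad\Sigma\ge-0.0007 .
\]
On $(0,0.03]$ the first bound and concavity give $\omega_-(G_h)\ge3.46\,\eps$. On $[0.03,0.11]$ and $[0.11,0.24]$ the concave function $H-0.0007$ exceeds the second and the third line in \eqref{eq_tangents}, respectively, as it does so at the endpoints. Thus $\min\spec G<\min\spec G_h$.
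\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By duality we may assume $\delta\ge1$. Every planar lattice has a basis which spans a triangle without obtuse angle. We let the side of intermediate length correspond to $(l,k)=(1,0)$. After scaling and an orthogonal map, the triangle has vertices $0$, $1$ and $\zeta=\frac12-\xi+iy$ with
\[
0\le\xi\le\tfrac12,\qquad|\zeta|\le1\le|\zeta-1| .
\]
Hence $y\le1$ and $\xi\ge|\frac12-v|$, where $v=\sqrt{1-y^2}$. If $\xi=0$, then $y=y_h$ and $\L$ is hexagonal. So $\xi>0$, and \eqref{eq_near} holds whenever $y\ge0.65$.

Propositions \ref{prop_large}, \ref{prop_upper} and \ref{prop_lower} now prove the theorem, except when $y<0.65$ and, for the upper bound, when $y<0.72$ and $\delta\le1.3$. We have $|\zeta|^2\le(1-v)^2+y^2=2y^2/(1+v)$. So the primitive vector corresponding to $\zeta$ has squared length $1/(\delta Y)$ with $Y\ge(1+v)/(2y)$. This exceeds $1.3537$ if $y<0.65$, and it exceeds $1.176$ if $y<0.72$. Proposition \ref{prop_far} covers both exceptions.
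\end{proof}

\end{document}
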